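\documentclass[10pt]{amsart}
\usepackage{amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ext}{{\textstyle\bigwedge}}

\title{Prescribing the Pontryagin form of a six-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first Pontryagin form of a Riemannian metric is a closed $4$-form whose cohomology class does not depend on the metric, and Yau has asked which representatives of this class occur. On every closed six-manifold we show that all representatives in an explicit open and dense set are Pontryagin forms of smooth metrics. The proof rests on several results about the linearized Chern-Simons form at the curvature tensors of Hessian geometry.
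\end{abstract}

\maketitle
\allowdisplaybreaks
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Chern-Weil theory represents characteristic classes by differential forms built from curvature, and one would like to know which representatives are obtained. The model case is the Calabi conjecture, proved in \cite{Y1}: on a compact K\"ahler manifold, every closed real $(1,1)$-form in the first Chern class comes from a K\"ahler metric. In his problem list \cite{Y2}, Yau asks the corresponding question for the Pontryagin forms of Riemannian metrics.

A good deal is known when one is free to choose a bundle, or a connection or Hermitian metric on it. Simons and Sullivan \cite{SS} realize exact even forms by Chern characters of connections, and \cite{TWZ} does this for exact odd forms and maps to the unitary group. Holomorphic versions are studied in \cite{PT}, \cite{P}, and Datta \cite{Da} considers top degree Pontryagin forms of connections on a fixed bundle. These results do not apply to Levi-Civita connections, which depend on far fewer functions. Indeed, the symbol of the equation $p_1(g)=\omega$ maps the trace free symmetric $2$-tensors on a hyperplane to the $3$-forms on that hyperplane. The two spaces have dimensions $14$ and $10$ on a six-manifold, $20$ and $20$ on a seven-manifold, and $27$ and $35$ on an eight-manifold. So six is the largest dimension in which this symbol is underdetermined. We know of no earlier general existence theorem in that dimension.

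In this paper we answer Yau's question for generic forms in dimension six. Call a $4$-form \emph{generic} if it is nowhere zero and transverse to the decomposable forms. These make up an open and dense subset of each cohomology class. We prove that \emph{on any closed six-manifold, every generic representative of the first Pontryagin class is the Pontryagin form of a smooth metric}, which may be taken uniformly close to any given metric (Definition \ref{defn:generic} and Theorem \ref{thm:main}). The Chern-Simons invariants can be prescribed at the same time (Corollary \ref{cor:char}). We do not settle the case of non-generic forms, or dimension seven.

Amari and Armstrong \cite{AA} showed that the Pontryagin forms of Hessian metrics vanish. We use an infinitesimal version of this fact to build metrics whose curvature is very large compared with both their Pontryagin form and $\omega$. After rescaling, these are approximate solutions. The main algebraic result is that, outside a set of codimension at least seven, a curvature tensor of Hessian type has a covector at which the symbol is onto (Proposition \ref{prop:codim}). Since seven exceeds the dimension, the exceptional set can be avoided on any six-manifold.

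The symbol need not be onto at every covector, so we do not correct the error by an elliptic argument. As in \cite{SS} and \cite[Corollary 2.7]{TWZ}, we split it into elementary terms, realize each by a model, and add. Here the models are pairs of waves in the manner of Nash \cite{N1}, and separation of frequencies takes the place of the direct sum. We also use K\"all\'en's iteration of amplitudes \cite{Ka}, Gromov's inversion of an operator along non-characteristic hypersurfaces \cite[2.3.8]{G} in a form resembling Kohn's multiplier ideals \cite{Ko}, and Donaldson's coloring argument for uniform transversality \cite{Do}. The versions we need are proved below. Two examples in linear algebra are calculated in the appendix.

\section{The Pontryagin form and its symbol}

Throughout, $M$ is a closed connected six-manifold, not necessarily orientable. Put $\Tr=-\frac1{8\pi^2}\tr$, so that $p_1(g)=\Tr(R_g\wedge R_g)$. If the Levi-Civita connections of $g$ and $g'$ are $\nabla$ and $\nabla+\theta$, the \emph{Chern-Simons form} \cite{CS} is
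\begin{equation}\label{eq:CS}
CS(g,g')=\Tr\left(2\theta\wedge R_g+\theta\wedge d^\nabla\theta+\tfrac23\theta\wedge\theta\wedge\theta\right).
\end{equation}
It satisfies $dCS(g,g')=p_1(g')-p_1(g)$. If $g''$ has connection $\nabla+\theta+\theta'$, then
\begin{equation}\label{eq:cocycle}
CS(g,g'')=CS(g,g')+CS(g',g'')-d\,\Tr(\theta\wedge\theta').
\end{equation}
We write $\gamma(k)$ for the derivative of the Levi-Civita connection in the direction of a symmetric tensor $k$. On Euclidean space,
\[
\gamma(k)_{ij}=\tfrac12\sum_m(\partial_jk_{im}+\partial_mk_{ij}-\partial_ik_{jm})\,dx_m .
\]

In linear algebra we identify vectors with covectors. The rows $A_j$ of a symmetric matrix $A$ are regarded as $1$-forms, and a curvature tensor as a skew matrix of $2$-forms. We put $x\odot y=xy^t+yx^t$.

\begin{defn}
The \emph{symbol} of an algebraic curvature tensor $R$ on $\R^6$ at a covector $\xi\neq0$ is the map
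\[
\sigma_\xi:\Sym^2\R^6\to\Ext^3\R^6/(\xi\wedge\Ext^2\R^6),\qquad
\sigma_\xi(A)=\sum_{i,j}\xi_iR_{ij}\wedge A_j .
\]
We say $\xi$ is \emph{regular} if $\sigma_\xi$ is onto. The \emph{area} of two symmetric matrices is the $3$-form
\[
a_\xi(A,A')=\xi\wedge\Big(|\xi|^2\sum_jA_j\wedge A'_j-A\xi\wedge A'\xi\Big).
\]
\end{defn}

The matrices $\xi\odot x$ lie in the kernel of $\sigma_\xi$ and have zero area with every matrix.

\begin{lem}\label{lem:plane}
Modulo $\xi\wedge\Ext^2\R^6$, the principal symbol of $k\mapsto2\Tr(\gamma(k)\wedge R)$ is a non-zero constant times $\sigma_\xi$. If $k=A\cos(\xi\cdot x)+A'\sin(\xi\cdot x)$, then
\[
\Tr(\gamma(k)\wedge d\gamma(k))=-\tfrac1{16\pi^2}\,a_\xi(A,A').
\]
\end{lem}

\begin{proof}
The symbol of $\gamma$ is $(\gamma_A)_{ij}=\frac12(\xi_jA_i-\xi_iA_j+A_{ij}\xi)$, which gives the first claim. For the second, $\tr(\gamma(k)\wedge d\gamma(k))=-\xi\wedge\tr(\gamma_A\wedge\gamma_{A'})=\frac12a_\xi(A,A')$.
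\end{proof}

For $C\in\Sym^3\R^6$ let $C_{ij}=\sum_kC_{ijk}e_k$, and define the curvature tensor
\[
R(C)_{ij}=\sum_kC_{ik}\wedge C_{kj}.
\]
Up to sign these are the curvature tensors of Hessian metrics, see \cite{AA}.

\begin{lem}\label{lem:hessian}
Let $u$ be a function on $\R^6$ with Hessian matrix $H$, and let $h=H^2$. Then $d\gamma(h)=R(\nabla^3u)$ and $\Tr(\gamma(h)\wedge d\gamma(h))=0$.
\end{lem}

\begin{proof}
The symmetry of third derivatives gives $\gamma(h)=H\,dH$, so $d\gamma(h)=dH\wedge dH$. The matrix $dH\wedge dH\wedge dH$ is skew, so its product with $H$ has trace zero.
\end{proof}

We now describe the forms to be prescribed. A $4$-form $\omega$ on $\R^6$ is decomposable exactly when $\star\omega\wedge\star\omega=0$. The non-zero decomposable forms are a submanifold of codimension six, along which the differential of $\omega\mapsto\star\omega\wedge\star\omega$ has rank six.

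\begin{defn}\label{defn:generic}
A $4$-form on $M$ is \emph{generic} if it is nowhere zero and, as a section of $\Ext^4T^*M$, is transverse to the submanifold of non-zero decomposable forms.
\end{defn}

This condition is $C^1$-open. It is $C^\infty$-dense in each de Rham class by Sard's theorem, since finitely many exact forms span every fiber. For a generic $\omega$ and any metric $g_0$ there are a non-empty finite set $M_0\subset M$ and $c>0$ with
\begin{equation}\label{eq:generic}
|\star\omega\wedge\star\omega|\geq c\,\mathrm{dist}(\cdot,M_0).
\end{equation}

\begin{lem}\label{lem:Theta}
For $0\neq\omega\in\Ext^4\R^6$, consider the linear map
\[
\R^6\otimes\Ext^2\R^6\to\Ext^3\R^6,\qquad\xi\otimes Z\wedge Z'\mapsto\xi\wedge\iota_{Z'}\iota_Z\omega .
\]
The image of the unit ball contains the ball of radius $c|\star\omega\wedge\star\omega|/|\omega|$, for an absolute constant $c>0$.
\end{lem}

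\begin{proof}
In a suitable orthonormal basis $\omega=t_1e_{3456}+t_2e_{1256}+t_3e_{1234}$ with $t_1\geq t_2\geq|t_3|$, where $e_{ij\cdots}=e_i\wedge e_j\wedge\cdots$. If $i\leq4<j$, then $t_1e_{ij}$ or $t_2e_{ij}$ is, up to sign, a contraction of $\omega$ with two basis vectors. So is $t_1e_{34}+t_2e_{12}$. Wedging these with basis vectors gives every basis $3$-form, multiplied by $\pm t_1$ or $\pm t_2$. Finally, $|\star\omega\wedge\star\omega|\leq4t_1t_2$.
\end{proof}

\section{Curvature tensors of Hessian type}

In this section we study the symbol of $R(C)$ for $C$ in the $56$-dimensional space $U=\Sym^3\R^6$. We identify a tensor $n\in U$ with the cubic polynomial $n(x)=\langle n,x^3\rangle$.

Number the basis $e_0,\dots,e_5$ and let $V=e_0^\perp$. The symbol at $e_0$ is determined by the $2$-forms $T_a=R_{0a}|_V$, $1\leq a\leq5$, and is given by
\[
\sigma_T:\Sym^2V\to\Ext^3V,\qquad\sigma_T(A)=\sum_aA_a\wedge T_a .
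\]
We regard $T$ as an element of the $35$-dimensional space
\[
\mathbb T=\Big\{(T_a)\ \Big|\ \sum_ae_a\wedge T_a=0\Big\}\Big/\{(e_a\wedge\theta)\mid\theta\in V\},
\]
on which $\sigma_T$ is well defined.

Adding a pure trace $\delta_{ij}\theta_k+\delta_{jk}\theta_i+\delta_{ki}\theta_j$ to $C$ changes $R(C)_{ij}$ by terms of the form $e_i\wedge\beta_j-e_j\wedge\beta_i$, so it changes no symbol. We may therefore assume that $C$ lies in the $51$-dimensional space $U'=\{C_{00a}=0,\ 1\leq a\leq5\}$. Such a $C$ consists of the number $C_{000}$, the matrix $S=(C_{0ab})\in\Sym^2V$, and the tensor $D=C|_V$. We have
\begin{equation}\label{eq:T}
T_a=\sum_bS_b\wedge D_{ab},\qquad\sigma_T(S)=0 .
\end{equation}
By rotation, $C(\xi,\cdot,\cdot)\in\ker\sigma_\xi$ for every $\xi$.

Suppose $S$ is diagonal with distinct entries $s_a$. Then $T_a=\sum_{b<k}(s_b-s_k)D_{abk}e_{bk}$. It follows that the fiber through $C$ of the map $C\mapsto(S,T)$ on $U'$ is a translate of the $11$-dimensional space
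\begin{equation}\label{eq:F}
F=\mathrm{span}(e_0^3,\dots,e_5^3,f_1,\dots,f_5).
\end{equation}
Here the non-zero components of $f_a\in\Sym^3V$ are, up to the order of the indices, $(f_a)_{akk}=1/(s_k-s_a)$ for $k\neq a$.

Let $\mathcal Z$ be the set of pairs $(S,T)$ such that $\sigma_T$ is not onto and $\sigma_T(S)=0$. We call such a pair \emph{good} if the following hold. The matrix $S$ has distinct eigenvalues $s_a$. The image of $\sigma_T$ is the kernel of a non-zero alternating form $\psi$. Lastly, for some $A\in\ker\sigma_T$ and some ordered orthonormal eigenbasis $e_a$ of $S$, the numbers $W_{ak}=\psi(Ae_a,e_a,e_k)$ give three linearly independent vectors
\begin{equation}\label{eq:good}
\Big(\sum_a(s_k-s_a)W_{ak}\Big)_{k\leq3},\qquad
\Big(\frac{W_{4k}}{s_k-s_4}\Big)_{k\leq3},\qquad
\Big(\frac{W_{5k}}{s_k-s_5}\Big)_{k\leq3}.
\end{equation}

\begin{lem}\label{lem:Z}
The set $\mathcal Z$ has dimension at most $36$, and the pairs in it which are not good form a set of dimension at most $35$.
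\end{lem}

\begin{proof}
We count dimensions over $\C$. Let $\mathcal J\subset\mathbb T\times\PP^9$ be the set of $(T,[\psi])$ with $\psi\circ\sigma_T=0$. For fixed $\psi$, the number of conditions on $T$ is $15$ minus the dimension of the space of $A$ with $\psi(\sigma_T(A))=0$ for all $T$. Taking $T_a=x_a\,x\wedge y$, we see that such an $A$ has $\psi(Ax,x,\cdot)=0$ for all $x$.

If $\psi$ is not decomposable, then $\psi(x,\cdot,\cdot)$ has rank four for generic $x$. So $Ax$ is parallel to $x$, and $A$ is scalar. If $\psi$ is decomposable, with two dimensional kernel $P$, then $Ax\in\C x+P$ for generic $x$, and so $A\in\C\,\mathrm{Id}+\Sym^2P$. In both cases the matrices found do satisfy the condition. Hence $\mathcal J$ is the union of a vector bundle $\mathcal J_1$ of rank $21$ over the non-decomposable $[\psi]$ and a vector bundle $\mathcal J_2$ of rank $24$ over the six dimensional Grassmannian. Both are irreducible of dimension $30$.

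If $\sigma_T$ has corank $c$, then $[\psi]$ varies in dimension $c-1$ and $S$ in dimension $c+5$. This gives $\dim\mathcal Z\leq36$. By Examples \ref{ex:dec} and \ref{ex:nondec} there are good pairs over both $\mathcal J_1$ and $\mathcal J_2$. So the locus $c\geq2$ has dimension at most $29$ in $\mathcal J$, and at most $35$ in $\mathcal Z$. Over the corank one part of $\mathcal J_i$, the quadruples $(T,[\psi],S,A)$ with $S,A\in\ker\sigma_T$ form an irreducible variety. The conditions defining a good pair are Zariski open on it, and they hold somewhere. The second claim follows, since for a real pair $A$ may be chosen real.
\end{proof}

\begin{prop}\label{prop:codim}
The algebraic set $\Sigma$ of those $C\in U$ for which $R(C)$ has no regular covector has codimension at least seven.
\end{prop}

\begin{proof}
Suppose that $\Sigma$ is, near $C$, a submanifold of codimension $d\leq6$, with normal space $N$. The set $\Sigma$ is invariant under rotations and under adding pure traces, so the elements of $N$ are trace free. By moving $(C,\xi)$ within $\Sigma\times S^5$, we may assume that the finitely many ranks and multiplicities considered below are constant near $(C,e_0)$, and that $C\in U'$. We work in such a neighborhood.

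First, $S$ has distinct eigenvalues. Otherwise, for each $\xi$ near $e_0$, the restriction of $C(\xi,\cdot,\cdot)$ to $\xi^\perp$ has a multiple eigenvalue whose multiplicity is constant along $\Sigma$. Its first variation along $\Sigma$ is scalar on the eigenspace. So $N$ contains the cubic $(\xi\cdot x)q(x)$ for every trace free quadratic form $q$ on the eigenspace. The pairs $(\xi,[q])$ form a family of dimension at least six, and a non-zero cubic has at most three linear factors. This contradicts $\dim\PP(N)\leq5$.

Take $e_1,\dots,e_5$ to be an eigenbasis of $S$, and let $r$ be the rank of the pairing between $N$ and $F$. The fibers of the map $C\mapsto(S,T)$ on $\Sigma\cap U'$ have dimension $11-r$, so its image $\mathcal Y\subset\mathcal Z$ satisfies
\[
\dim\mathcal Y=40-d+r\leq36 .
\]
Thus $N\neq0$, and we may assume $n(e_0)\neq0$ for some $n\in N$. Then $1\leq r\leq2$, and either $\dim\mathcal Y=36$, or $d=6$ and $r=1$.

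Before treating these cases, we collect some identities. For $n\in N\cap F^\perp$ and $a\neq k$ in $\{1,\dots,5\}$, put
\[
W_{ak}=\frac{n_{aak}}{s_a-s_k},\qquad l_k=n_{00k},\qquad m_{ak}=\sum_{b\neq a}D_{akb}W_{ab}.
\]
Since $n$ is trace free and orthogonal to $f_k$ and $e_k^3$, we have
\begin{equation}\label{eq:W}
\sum_{a\neq k}W_{ak}=0,\qquad l_k=\sum_{a\neq k}(s_k-s_a)W_{ak}.
\end{equation}
Move $e_0$ in the direction $e_k$, and move the eigenbasis with it. For $a\neq k$, perturbation theory gives $\dot e_a=\sum_{b\neq a}D_{akb}e_b/(s_a-s_b)$. Hence the derivatives of $n(e_0)$ and $n(e_a)$ are $3l_k$ and $3m_{ak}$. By constancy of rank, a linear relation among the functionals $e_i^3$ on $N$ extends smoothly along this motion. We differentiate it and use $n(e_i)=0$. The result is that, if $c_k=0$,
\begin{equation}\label{eq:relation}
c_0e_0^3+\sum_{a\geq1}c_ae_a^3\perp N\quad\Longrightarrow\quad c_0l_k+\sum_{a\geq1,\ a\neq k}c_am_{ak}=0 .
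\end{equation}

Next let $C$ move in its fiber, and let $u_a$ be the coefficient of $f_a$ in the displacement. As functionals on $U'$, the elements of $N\cap F^\perp$ are the pullbacks of the conormal vectors of $\mathcal Y$ at $(S,T)$. By \eqref{eq:T}, the derivative of $T$ with respect to $D$ depends only on $S$. So for a fixed conormal vector, $n|_V$ is constant along the fiber. Thus $W$ and $l$ are constant, and
\begin{equation}\label{eq:m}
m_{ak}=\text{constant}+u_a\frac{W_{ak}}{s_k-s_a}.
\end{equation}

\emph{Suppose $\dim\mathcal Y=36$.} By Lemma \ref{lem:Z} we may assume $(S,T)$ is good, with $\psi$, $A$ and the ordering as in the definition. Since the corank is constant along $\Sigma$, the functional $\dot C\mapsto\psi(\sigma_{\dot T}(A))$ is an element $n$ of $N\cap F^\perp$. For $x\in V$ we have $n(x)=\psi(Ax,Sx,x)$, so $3W_{ak}=\psi(Ae_a,e_a,e_k)$.

Let $r'\in\{1,2\}$ be the rank of $e_0^3,e_4^3,e_5^3$ on $N$. The pairing of $N$ with the subspace $u_4=u_5=0$ of $F$ has rank at least $r'$. So the projection of the fiber to the $(u_4,u_5)$-plane has rank at least $2-(r-r')\geq r'$. By \eqref{eq:relation}, the vectors $(l_k)$, $(m_{4k})$, $(m_{5k})$, with $k\leq3$, have rank at most $r'$ all along the fiber. But by \eqref{eq:W}, \eqref{eq:m} and the independence of \eqref{eq:good}, their determinant is a polynomial in which $u_4u_5$ has non-zero coefficient, and they have rank one for at most one value of $(u_4,u_5)$. This excludes both $r'=2$ and $r'=1$.

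\emph{Suppose $d=6$ and $r=1$.} Now $N\cap F^\perp=\{n\in N\mid n(e_0)=0\}$, and the $u_a$ vary freely on the fiber. By \eqref{eq:relation} there are numbers $\kappa_a$, independent of $n$ and $k$, with $m_{ak}=\kappa_al_k$. Varying $u_a$ in \eqref{eq:m} gives numbers $\nu_a$ with
\[
W_{ak}=\nu_a(s_k-s_a)l_k\qquad\text{for all $n\in N\cap F^\perp$ and $k\neq a$.}
\]

The rank of $n\mapsto l\in V$ is the rank of the differential of the rational map $\PP^5\dashrightarrow\PP^5$ defined by the cubics in $N$. It is at least two. For otherwise the complex image would be a curve spanning $\PP^5$, hence of degree at least five, and a general cubic in $N\otimes\C$ would have at least five components. So the vectors $l$ contain a plane $\Pi\subset V$. By \eqref{eq:W}, for at least two values of $k$,
\[
\sum_a\nu_a(s_k-s_a)=0,\qquad\sum_a\nu_a(s_k-s_a)^2=1 .
\]
Therefore $\sum\nu_a=\sum\nu_as_a=0$ and $\nu\neq0$. It follows that three of the $\nu_a$ are non-zero, say those with $a=1,2,3$. The equations $m_{ak}=\kappa_al_k$ now read
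\begin{equation}\label{eq:conditions}
D(e_a,e_k,(S-s_a)l)=\kappa_a'\,l_k\qquad(a\leq3,\ k\neq a,\ l\in\Pi).
\end{equation}

For fixed $S$ we count the solutions $D$. Choose an echelon basis of $\Pi$, whose last non-zero coordinates are in positions $i<j$. Such planes form a cell of dimension $i+j-3$. The left sides of \eqref{eq:conditions} pair $D$ with certain cubics. In the lexicographic order with $x_5>\dots>x_1$, their leading monomials include all
\[
x_ax_bx_k\qquad\text{with}\quad a\leq3,\quad b\in\{i,j\}\setminus\{a\},\quad k\neq a .
\]
Counting the distinct ones gives the following table.
\[
\begin{array}{c|c|c}
&\text{monomials}&\text{dimension of the cell}\\ \hline
(i,j)=(4,5)&15&6\\
i\leq3<j&14&\leq5\\
j\leq3&11&\leq2
\end{array}
\]
Allowing also for the three numbers $\kappa'_a$, the possible $D$ have codimension at least six in every case. So the pairs $(S,D)$ coming from $\Sigma\cap U'$ have dimension at most $44$. However $\Sigma\cap U'$ has dimension $45$, and its projection to $(S,D)$ is an immersion because $e_0^3$ is not tangent to it. This is a contradiction.
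\end{proof}

\begin{prop}\label{prop:areas}
There is $C_*\in U$ such that $\Ext^3\R^6$ is spanned by the areas $a_\xi(A,A')$, where $\xi$ is regular for $R(C_*)$ and $A,A'\in\ker\sigma_\xi$.
\end{prop}

\begin{proof}
The $C\in U'$ for which $e_0$ is not regular have codimension at least two. Indeed, a multiple eigenvalue of $S$ is a condition of codimension two, and the remaining such $C$ have dimension at most $36+11$. So for a dense set of $C$, the non-regular $\xi\in S^5$ have codimension at least two.

Let $C^0\in U$ have $C^0_{ijk}=0$ whenever $i,j,k$ are distinct, let $t\in\R^6$, and put $C^\lambda=C^0+\lambda\sum t_ie_i^3$. Then
\[
R(C^\lambda)_{ij}=R(C^0)_{ij}+\lambda k_{ij}e_{ij},\qquad k_{ij}=t_iC^0_{ijj}+t_jC^0_{iij}.
\]
For $v\in V$ put $\xi=e_0+v/\lambda$. Working modulo $\xi\odot\R^6$ and $\xi\wedge\Ext^2\R^6$, we regard $\sigma_\xi$ as a map $\Sym^2V\to\Ext^3V$. As $\lambda\to\infty$ it converges, smoothly in $v$, to $\sigma_{T(v)}$, where
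\[
T(v)_a=e_a\wedge\theta_a(v),\qquad\theta_a(v)=\theta_a(0)+\sum_{b\neq a}v_b(k_{0a}-k_{ab})e_b .
\]
Here $T(0)$ is the tensor associated to $C^0$. The kernel element $C^\lambda(\xi,\cdot,\cdot)$ converges to the diagonal matrix with entries $s_a(v)=C^0_{0aa}+t_av_a$. Let $\Delta(v)$ be the determinant of $\sigma_{T(v)}$ on the ten dimensional space of matrices with zero diagonal.

We have $\sigma_{T(v)}(e_4\odot e_5)=e_{45}\wedge(\theta_5(v)-\theta_4(v))$. We claim that for generic $(C^0,t)$ this vanishes at exactly one $v$ with $v_4=v_5=0$, and that there $d\Delta\neq0$ and $s_4(v)\neq s_5(v)$. These conditions are Zariski open, so one instance suffices. Take $t=(1,0,\dots,0)$ and distinct $s_a=C^0_{0aa}$. By \eqref{eq:T} we can arrange that $T(0)$ is the tensor of Example \ref{ex:dec}. Then $k_{0a}-k_{ab}=s_a$ and $v=0$. The matrix defining $\Delta(0)$ has rank nine, so $\partial\Delta/\partial v_1$ is a non-zero multiple of $(s_5-s_4)\psi(e_4,e_5,e_1)\neq0$. This proves the claim.

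Now take $\lambda$ large, and take $C_*$ in the dense set above and sufficiently near $C^\lambda$. The corresponding determinant for $C_*$ vanishes on a smooth hypersurface passing near $v$, and this hypersurface contains regular covectors. At such a covector $\xi$ the kernel contains a matrix near $e_4\odot e_5$. Its area with $C_*(\xi,\cdot,\cdot)$ is near $(s_5(v)-s_4(v))e_{045}$. For generic $(C^0,t)$ this applies to all permutations of the indices at once. So we obtain areas near non-zero multiples of all twenty basis $3$-forms.
\end{proof}

\section{Approximate solutions}

A \emph{system} is a list of twenty triples $(\xi_j,A_j,A_j')$, each consisting of a covector and two symmetric matrices. It is \emph{regular} for a curvature tensor if all the $\xi_j$ are. Its areas $a_j$ are then the areas of the orthogonal projections of the two matrices to $\ker\sigma_{\xi_j}$. They depend smoothly on the curvature tensor and the inner product. By Proposition \ref{prop:areas}, some system is regular for $R(C_*)$ and has areas forming a basis.

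The areas need not form a basis at other points of $U$. The next result shows that the operator
\[
L_u(k,b)=2\Tr\big(\gamma(k)\wedge R(\nabla^3u)\big)-db
\]
makes up the difference. Here $u$ is a function on $\R^6$ and $b$ is a $2$-form. Let $J^m$ be the space of derivatives $(u_\alpha)_{3\leq|\alpha|\leq m}$ at a point.

\begin{prop}\label{prop:inverse}
There are $m$ and an algebraic set $\mathcal B\subset J^m$ of codimension at least seven with the following property. Near each point outside $\mathcal B$ there are a regular system, and linear differential operators $P,P_1,\dots,P_{20}$ of order at most $m$ whose coefficients are smooth functions on $J^m$, such that
\begin{equation}\label{eq:inverse}
E=L_uPE+\sum_j(P_jE)\,a_j\qquad\text{for every $3$-form $E$.}
\end{equation}
\end{prop}

\begin{proof}
If $C\notin\Sigma$, its regular covectors are dense. So we can perturb the system for $C_*$ to one which is also regular for $R(C)$. For this system let $q=\prod_j\det(\sigma_{\xi_j}\sigma_{\xi_j}^t)$, a polynomial on $U$. Finitely many of the sets $\{q\neq0\}$ cover $U\setminus\Sigma$. By Proposition \ref{prop:codim} it suffices to work over one of them.

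Let $\mathcal P=\C[u_\alpha:|\alpha|\geq3][1/q]$. The total derivatives act on this ring, and we write $Df\in\mathcal P^6$ for the total gradient of $f$. The determinant $\Delta$ of the twenty areas is a non-zero element of $\mathcal P$. Let $\mathcal R$ be the set of operators of the form $L_uP+\Delta P'$, where $P$ and $P'$ have coefficients in $\mathcal P$. It is closed under composition on the right, so
\[
I=\{f\in\mathcal P\mid f\cdot\mathrm{Id}\in\mathcal R\}
\]
is an ideal containing $\Delta$. Let $\vartheta(\xi)$ be any maximal minor of the principal symbol of $L_u$. Wherever $q\neq0$, some such minor is a non-zero polynomial in $\xi$.

We claim that $f\in\sqrt I$ implies $\vartheta(Df)\in\sqrt I$. Write $\vartheta=\vartheta(Df)$. By Cramer's rule there is a matrix $Y$ whose product with the symbol at $Df$ is $\vartheta\cdot\mathrm{Id}$. Since $L_u$ has order one,
\[
L_u\circ(f^j\vartheta^{i+1}Y)=jf^{j-1}\vartheta^{i+2}\,\mathrm{Id}+f^j\vartheta^iP''
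\]
for some operator $P''$. Thus $f^j\vartheta^i\in I$ implies $f^{j-1}\vartheta^{i+2}\in I$ for $j\geq1$, and the claim follows.

Let $I_0=\sqrt{(\Delta)}$. Let $I_{k+1}$ be the radical of the ideal generated by $I_k$ and all $\vartheta(Df)$ with $f\in I_k$. Each $I_k$ is contained in $\sqrt I$ and is generated by functions of finitely many variables. We show by induction that its complex zero set has codimension at least $k+1$.

Let $\mathcal V$ be a component of the zero set of $I_k$. Let $n\geq3$ be least such that $\mathcal V$ is defined by derivatives of order at most $n$. Some $f$ of order at most $n$ vanishes on $\mathcal V$ and has $(\partial f/\partial u_\alpha)_{|\alpha|=n}\neq0$ at a general point of $\mathcal V$. We have
\[
(Df)_i=\sum_{|\alpha|=n}\frac{\partial f}{\partial u_\alpha}\,u_{\alpha+i}+\text{terms of order at most }n .
\]
The variables of order $n+1$ are free on $\mathcal V$. The linear map from them to $\C^6$ is onto, since its transpose is multiplication by a non-zero polynomial. So some $\vartheta(Df)$ does not vanish identically on $\mathcal V$. Choose $f'$ vanishing on the other components but not on $\mathcal V$. Then $f'f\in I_k$, and $D(f'f)=f'Df$ on $\mathcal V$. As $\vartheta$ is homogeneous, $I_{k+1}$ does not vanish on $\mathcal V$. This completes the induction.

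Outside the zero set of $I_6$, some $f\in I$ is non-zero. Apply the identity for $f\cdot\mathrm{Id}$ to $E/f$, express the multiple of $\Delta$ through the $a_j$ by Cramer's rule, and take real parts. Finitely many $f$ suffice, so we can choose a common $m$.
\end{proof}

Fix a metric $g_0$ on $M$, and for small $\eps>0$ put $G=\eps^{-2}g_0$. From now on distances and the $C^r$ norms $\|\cdot\|_r$ refer to $G$. For $\mu\geq1$ we write
\[
f=O_\mu(t)\qquad\text{if}\qquad\|f\|_r\leq C_r\,t\mu^r\quad\text{for all }r\geq0,
\]
with constants independent of $\eps$ and of all size and frequency parameters. Let $M_0$ be a finite set, and extend it to a maximal $1$-separated set. Around each point $x$ of the latter we use normal coordinates on the ball $B_x(4)$. In these coordinates $G$ is Euclidean up to $O_1(\eps^2)$.

\begin{lem}\label{lem:u}
There are $c>0$ and, for small $\eps$, functions $u=O_1(1)$ on $M$ such that in each chart the jet of $u$ on $B_x(3)$ stays at distance at least $c$ from $\mathcal B$. For $x\in M_0$ we may require that $\nabla^3u$ lie on $B_x(3)$ in a given neighborhood of $C_*$.
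\end{lem}

\begin{proof}
Let $\chi_x$ be a fixed cutoff, supported in $B_x(4)$ and equal to $1$ on $B_x(3)$. Start with the sum over $x\in M_0$ of $\chi_x$ times the cubic with third derivative $C_*$. Color the balls $B_x(4)$ with a bounded number of colors, so that balls of the same color are disjoint.

We treat one color at a time, adding $\chi_xp$ on each ball, where $p$ is a polynomial with coefficients in the ball of radius $\eta$ in $J^m$. At a given point of $B_x(3)$, the set of $p$ for which the new jet is within $O(c)$ of $\mathcal B$ has measure $O(c^7)$. A $c$-net in $B_x(3)$ has $O(c^{-6})$ points, and the jets are uniformly Lipschitz. So for some $c=c(\eta)>0$ there is a $p$ achieving distance $2c$ on all of $B_x(3)$. Choosing each $\eta$ much smaller than the previous values of $c$ preserves half of every earlier bound.
\end{proof}

Let $\omega=p_1(g_0)+d\alpha$ be generic, with $M_0$ as in \eqref{eq:generic}. Our unknown is a triple $w=(h,X,b)$ of a symmetric tensor, a vector field and a $2$-form. Put
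\[
g=G+\eps h,\qquad\rho=\eps^{-1}R_g,\qquad f_X=\exp^GX,\qquad H(X)=\int_If_{tX}^*\omega,
\]
where the last integral is along the fiber of $M\times[0,1]\to M$, so that $dH(X)=f_X^*\omega-\omega$. Define
\begin{equation}\label{eq:Phi}
\Phi(w)=\eps^{-2}\big(CS(G,g)-\alpha-H(X)\big)-db .
\end{equation}
If $\Phi(w)=0$, then $p_1(g)=f_X^*\omega$.

We have $R_G=O_1(\eps^2)$, $\alpha=O_1(\eps^3)$ and $\omega=O_1(\eps^4)$. So on bounded sets $\Phi(w)$ and $\rho$ are smooth functions of the point and the $2$-jet $j^2w$, with bounds independent of $\eps$. Take $u$ from Lemma \ref{lem:u}, and let $w_*=((\nabla^2u)^2,0,0)$. By \eqref{eq:CS} and Lemma \ref{lem:hessian}, in each chart
\begin{equation}\label{eq:start}
\Phi(w_*)=O_1(\eps),\qquad\rho(w_*)=R(\nabla^3u)+O_1(\eps).
\end{equation}

By compactness we can cover $M$, with bounded overlap, by \emph{small balls} of a fixed radius less than $1/2$, each contained in some $B_x(3)$, such that on each of them one of finitely many identities \eqref{eq:inverse} holds with uniform bounds. Fix $\eta>0$, independent of $\eps$, so small that the following hold on
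\[
\mathcal U=\{w\mid\|w-w_*\|_2\leq\eta\}.
\]
The map $f_X$ is a diffeomorphism, uniformly $C^1$-close to the identity, moving points by less than $1$. The system chosen on each small ball is uniformly regular for $(g,\rho)$. Lastly, on $B_x(3)$ for $x\in M_0$, the system for $C_*$ is uniformly regular and its areas are uniformly independent.

\section{Oscillating corrections}

In this section $w\in\mathcal U$ and $j^2w=O_\mu(1)$. Put $\omega'=f_X^*\omega$. We record an increment $(k,Y,b')$ of $w$ as $z=(k,Z,b')$, where $df_X(Z)=\frac{d}{dt}f_{X+tY}|_{t=0}$, and we write $w+z$ for the new triple. For $\|z\|_2$ small,
\begin{equation}\label{eq:expand}
\Phi(w+z)=\Phi(w)+Lz+Q(z)+\Phi_3(z)+d\Psi(z),
\end{equation}
where, with $\gamma$ taken at the metric $g$,
\begin{align*}
Lz&=2\Tr(\gamma(k)\wedge\rho)-\eps^{-2}\iota_Z\omega'-db',\\
Q(z)&=\Tr(\gamma(k)\wedge d\gamma(k))-\tfrac12\eps^{-2}\sum_adx_a\wedge\iota_{\partial_aZ}\iota_Z\omega'+Q_0(z).
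\end{align*}
Here $Q_0$ consists of terms quadratic in $k$ with at most two derivatives in all, and terms quadratic in $Z$ with no derivatives. The term $\Phi_3$ is a function of $j^2z$ vanishing to third order at $0$, and $\Psi$ is a function of $j^1z$ vanishing at $0$. All of them depend smoothly on $j^2w$, uniformly in $\eps$.

To obtain \eqref{eq:expand}, use \eqref{eq:cocycle} to replace the change in $CS(G,g)$ by $CS(g,g+\eps k)$. Use Stokes' theorem on the triangle with vertices $0,X,X+Y$ to replace the change in $H$ by $\int_If_{X+tY}^*\omega$. These two replacements produce $d\Psi$, and the rest is Taylor's formula.

Let $\Lambda\geq1$ and $\lambda=\mu\Lambda$. Let $\phi$ be a locally defined function whose differential $\xi=O_1(1)$ is bounded away from zero and uniformly regular. To a compactly supported complex \emph{amplitude} $\zeta=(A,Z,B)$ we associate the wave
\[
z(\zeta)=\lambda^{-1/2}\,\re\big(e^{i\lambda\phi}(\lambda^{-1}A,\,Z,\,\lambda^{-1}B)\big).
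\]
Then $Lz(\zeta)=\lambda^{-1/2}\re\big(e^{i\lambda\phi}(\mathfrak s\zeta+\lambda^{-1}L_1\zeta)\big)$, where $L_1$ has order one and coefficients $O_\mu(1)$. By Lemma \ref{lem:plane}, in a $g$-orthonormal frame,
\[
\mathfrak s\zeta=ic_0\sum_{j,k}\xi_j\rho_{jk}\wedge A_k-\eps^{-2}\iota_Z\omega'-i\xi\wedge B
\]
for a real constant $c_0\neq0$. Since $\xi$ is regular, $\mathfrak s$ has a right inverse $\mathfrak r=O_\mu(1)$ whose values have $Z=0$.

\begin{lem}\label{lem:waves}
Fix an integer $N\geq1$.
\begin{enumerate}
\item For a compactly supported complex $3$-form $E=O_\mu(t)$ there is $z=O_\lambda(t)$ with $Lz=\re(e^{i\lambda\phi}E)+O_\lambda(t\Lambda^{-N})$.
\item If $\mathfrak s\zeta=0$ and $\zeta=O_\mu(t)$, there is $\zeta^\sharp=\zeta+O_\mu(t/\Lambda)$, depending linearly on $\zeta$, with $Lz(\zeta^\sharp)=O_\lambda(t\Lambda^{-N})$.
\end{enumerate}
Neither construction enlarges supports.
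\end{lem}

\begin{proof}
For any amplitude put $\zeta^\sharp=\sum_{n<N}(-\lambda^{-1}\mathfrak rL_1)^n\zeta$. Each application of $\lambda^{-1}L_1$ gains a factor $\mu/\lambda$. So the sum $(\mathfrak s+\lambda^{-1}L_1)\zeta^\sharp$ telescopes to $\mathfrak s\zeta$ plus a term smaller than $\zeta$ by $\Lambda^{-N}$. This proves (2). For (1) take $\zeta=\lambda^{1/2}\mathfrak rE$.
\end{proof}

For $\zeta=O_\mu(t)$, substitution in $Q$ gives
\begin{equation}\label{eq:Q}
Q(z(\zeta))=\mathfrak q(\zeta)+\mathfrak q_1(\zeta)+\re\big(e^{2i\lambda\phi}O_\mu(t^2)\big).
\end{equation}
Here $\mathfrak q_1(\zeta)=O_\mu(t^2/\Lambda)$ is a quadratic differential expression in $\zeta$. By Lemma \ref{lem:plane}, for $\zeta=(A-iA',Z-iZ',B)$ with $A,A',Z,Z'$ real, the leading term is
\[
\mathfrak q(\zeta)=-\tfrac1{16\pi^2}\,a_\xi(A,A')-\tfrac12\eps^{-2}\,\xi\wedge\iota_{Z'}\iota_Z\omega' .
\]

\begin{defn}
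A \emph{pair} on a small ball consists of a uniformly regular constant covector $\xi$, taken from a fixed finite set, and amplitudes $\zeta,\zeta'=O_\mu(1)$ in $\ker\mathfrak s$, defined on the whole ball, with $\mathfrak q(\zeta)=\mathfrak q(\zeta')=0$. Its \emph{mean} is $\mathfrak a=\mathfrak q(\zeta+\zeta')$. Thus $\mathfrak q(t\zeta+t'\zeta')=tt'\mathfrak a$ for real functions $t,t'$.
\end{defn}

\begin{ex}\label{ex:pairs}
Real sections $A,A'$ of $\ker\sigma_\xi$ give a pair $\zeta=(A,0,B)$, $\zeta'=-i(A',0,B')$, for suitable real $B,B'$. After multiplying $\zeta'$ by a constant, its mean is $a_\xi(A,A')$. So the areas of a regular system are means of pairs.

Coordinate vector fields $Z,Z'$ also give a pair. Since $\xi$ is regular, we can find $\zeta=(iA,Z,iB)$ and $\zeta'=-i(iA',Z',iB')$ in $\ker\mathfrak s$, with $A,A',B,B'$ real and $O_\mu(\eps^2)$. The mean is
\[
-\tfrac12\eps^{-2}\,\xi\wedge\iota_{Z'}\iota_Z\omega'+O_\mu(\eps^4).
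\]
\end{ex}

The following proposition is the only place where errors are actually corrected. It will be used with two different choices of parameters.

\begin{prop}\label{prop:correct}
Suppose $\Phi(w)=O_\mu(\delta)$, $K\geq1$, $\Lambda\geq K^4$ and $\delta\lambda^{10}\leq1$. Suppose we are given a bounded number of pairs on each small ball, with means $\mathfrak a_j$, and cutoffs $\chi_j=O_1(1)$ supported in these balls. Finally, suppose there are linear maps $P,P_j$ on $3$-forms, with $P_jE$ supported where $\chi_j=1$, such that $E=O_\mu(1)$ implies
\begin{equation}\label{eq:hyp}
PE,\ P_jE=O_\mu(K),\qquad E-LPE-\sum_j(P_jE)\mathfrak a_j=O_\mu(\Lambda^{-1/2}).
\end{equation}
Then, for each $N$ and for $\delta$ small enough, there is $z=O_\lambda(\delta^{1/2}\lambda^2)$ with
\[
\Phi(w+z)=O_\lambda(\delta^{3/2}\lambda^9+\Lambda^{-N}).
\]
The constants, and the bound on $\delta$, depend only on $N$ and the constants in the hypotheses.
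\end{prop}

\begin{proof}
Label the pairs by bounded integers $n_j\geq0$, so that distinct pairs on intersecting balls have distinct labels. Give the $j$-th pair the linear phase $\phi_j$ with differential $\xi_j$, and the frequency $J^{n_j}\lambda$ in place of $\lambda$. Regularity is an open condition invariant under scaling. So for a large constant $J$, the differentials of $J^{n_j}\phi_j\pm J^{n_k}\phi_k$, $j\neq k$, are uniformly regular where defined.

For functions $c=(c_j)=O_\mu(K\delta)$, with $c_j$ supported where $\chi_j=1$, put
\[
z_j=z\big((\delta^{1/2}\chi_j\zeta_j+\delta^{-1/2}c_j\zeta'_j)^\sharp\big).
\]
The amplitudes are $O_\mu(K\delta^{1/2})$. By \eqref{eq:Q},
\[
Q\Big(\sum_jz_j\Big)=\sum_jc_j\mathfrak a_j+\mathfrak m(c)+\text{oscillating terms}.
\]
Each oscillating term has a uniformly regular phase and a coefficient $O_\mu(K^2\delta)$. The term $\mathfrak m(c)$ is quadratic in the amplitudes and gains a factor $1/\Lambda$. Hence $\mathfrak m(0)=O_\mu(\delta)$, and
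\[
\mathfrak m(c)-\mathfrak m(c')=O_\mu(Kt/\Lambda)\qquad\text{if }c-c'=O_\mu(t).
\]

For a further increment $y$, put $E=\Phi(w)+Ly+\sum c_j\mathfrak a_j+\mathfrak m(c)$. Start from $y=0$ and $c=0$, where $E=O_\mu(\delta)$, and repeatedly replace $(y,c_j)$ by $(y-PE,c_j-P_jE)$. By \eqref{eq:hyp}, each replacement improves the bound on $E$ by the factor $\Lambda^{-1/2}+K^2/\Lambda\leq2\Lambda^{-1/2}$. After $2N$ steps we have $y,c=O_\mu(K\delta)$ and $E=O_\mu(\Lambda^{-N})$.

By Lemma \ref{lem:waves}(1) there is $y'=O_\lambda(K^2\delta)$ such that $Ly'$ cancels the oscillating terms up to $O_\lambda(\Lambda^{-N})$. Put $z'=\sum z_j+y+y'$. By Lemma \ref{lem:waves}(2),
\[
\Phi(w)+Lz'+Q\Big(\sum_jz_j\Big)=O_\lambda(\Lambda^{-N}).
\]
Since $K^2\leq\lambda$, the $2$-jets of $\sum z_j$ and $y+y'$ are $O_\lambda(\delta^{1/2}\lambda^3)$ and $O_\lambda(\delta\lambda^3)$. So $Q(z')-Q(\sum z_j)$ and $\Phi_3(z')$ are $O_\lambda(\delta^{3/2}\lambda^9)$. We obtain $z$ by adding $\Psi(z')=O_\lambda(\delta^{1/2}\lambda^2)$ to the last component of $z'$, which cancels the exact term in \eqref{eq:expand}.
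\end{proof}

\section{Realizing the Pontryagin form}

We first reduce the error below any given power of $\eps$, using the identity \eqref{eq:inverse}.

\begin{lem}\label{lem:first}
For any $n\geq0$ and for small $\eps$, there are $1\leq\mu\leq\eps^{-1/100}$ and $w$ such that
\[
j^2(w-w_*)=O_\mu(\eps^{1/3}),\qquad\Phi(w)=O_\mu(\eps^{(5/4)^n}).
\]
\end{lem}

\begin{proof}
Put $\delta_i=\eps^{(5/4)^i}$ and $\mu_i=\eps^{-\kappa(4m+1)^i}$, where $\kappa>0$ is chosen so that $\mu_n=\eps^{-1/100}$. By \eqref{eq:start}, $w_*$ satisfies the estimates with $\delta_0$ and $\mu_0$. Suppose $w$ satisfies them with $\delta=\delta_i$ and $\mu=\mu_i$, where $i<n$.

Take $K=\mu^m$ and $\Lambda=K^4$, so that $\lambda=\mu_{i+1}$. On each small ball use the pairs whose means are the areas of its system. Define $P$ and $P_j$ by applying the operators in \eqref{eq:inverse} to the terms of a partition of unity, giving $PE$ the component $Z=0$. On such increments the coefficients of $L-L_u$ are $O_\mu(\eps^{1/3})$. So are the differences between the areas for $(g,\rho)$ and those for $R(\nabla^3u)$. Thus the remainder in \eqref{eq:hyp} is $O_\mu(\eps^{1/3}\mu^{m+1})$, which is $O_\mu(\Lambda^{-1/2})$ because $\lambda\leq\eps^{-1/100}$.

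Apply Proposition \ref{prop:correct}, with $N$ so large that $\Lambda^{-N}\leq\delta^2$. This choice is independent of $\eps$. The new error is $O_\lambda(\delta^{5/4})$, and $j^2z=O_\lambda(\eps^{1/2}\lambda^4)=O_\lambda(\eps^{1/3})$.
\end{proof}

This procedure cannot be repeated indefinitely, since \eqref{eq:inverse} is only available for curvature of Hessian type. But once the error is so small that powers of $\eps$ no longer matter, we can use the second kind of pair in Example \ref{ex:pairs}.

\begin{lem}\label{lem:second}
For each integer $s\geq1000$ there is $\delta(s)>0$ with the following property, for all $\eps$ below a bound independent of $s$. Suppose $\delta\leq\min(\delta(s),\eps^{240s})$ and
\[
\|w-w_*\|_2\leq\eta/2,\qquad\|\Phi(w)\|_0\leq\delta,\qquad\|w\|_{s+2}\leq\delta^{-5}.
\]
Then there is a smooth $w'$ with
\[
\|w'-w\|_{\lfloor s/100\rfloor}\leq\delta^{1/4},\qquad\|\Phi(w')\|_0\leq\delta^{5/4},\qquad\|w'\|_{s+3}\leq\delta^{-25/4}.
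\]
\end{lem}

\begin{proof}
Apply Nash's smoothing operator \cite{N2} at frequency $\tau=\delta^{-6/s}$, using our charts and a partition of unity. This gives $\bar w$ with
\[
j^2\bar w=O_\tau(1),\qquad\|\bar w-w\|_r\leq C_s\tau^{r-s-2}\delta^{-5}=C_s\delta\tau^{r-2}\quad(r\leq s+2).
\]
So $\bar w\in\mathcal U$, $\|\Phi(\bar w)\|_0\leq C_s'\delta$ and $\Phi(\bar w)=O_\tau(1)$. Interpolating between $C^0$ and $C^{100r}$ gives $\Phi(\bar w)=O_\tau(\delta^{0.99})$.

We now choose pairs at $\bar w$. On a small ball which comes within distance $2$ of $M_0$, use the system for $C_*$, whose areas are uniformly independent. On any other small ball, choose six independent regular covectors near one covector of its system, and use all the pairs given by coordinate vector fields. The image of such a ball under $f_X$ has $g_0$-distance at least $\eps$ from $M_0$. By \eqref{eq:generic}, Lemma \ref{lem:Theta} and Example \ref{ex:pairs}, the matrix of means is $O_\tau(\eps^2)$ and is onto, with least singular value at least
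\[
c\eps^3-C\eps^4\geq\tfrac12c\eps^3 .
\]
The constants in this last inequality depend only on $\mathcal U$ and $\omega$.

The $r$-th derivative of the map $\mathfrak a\mapsto\mathfrak a^t(\mathfrak a\mathfrak a^t)^{-1}$ is bounded by a constant times the $(r+1)$-st power of the inverse of the least singular value. So the matrix of means has a right inverse which is $O_{\tau/\eps}(\eps^{-3})$. Using a partition of unity, \eqref{eq:hyp} holds with $P=0$ and no remainder, for
\[
\mu=\tau/\eps,\qquad K=\eps^{-3},\qquad\Lambda=\delta^{-1/(20s)}.
\]
Since $\delta\leq\eps^{240s}$, we have $\Lambda\geq K^4$ and $\lambda=\mu\Lambda\leq\delta^{-6.1/s}$.

Apply Proposition \ref{prop:correct} with $\delta^{0.99}$ in place of $\delta$ and with $N=40s$, and put $w'=\bar w+z$. Up to constants depending on $s$,
\begin{align*}
\|w'-w\|_{\lfloor s/100\rfloor}&\lesssim\delta\tau^{s/100}+\delta^{0.495}\lambda^{2+s/100}\lesssim\delta^{0.4},\\
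\|\Phi(w')\|_0&\lesssim\delta^{1.485}\lambda^9+\delta^2\lesssim\delta^{1.4},\\
\|w'\|_{s+3}&\lesssim\tau^{s+1}+\delta^{0.495}\lambda^{s+5}\lesssim\delta^{-6.2}.
\end{align*}
The constants are absorbed by taking $\delta(s)$ small.
\end{proof}

\begin{thm}\label{thm:main}
Let $M$ be a closed six-manifold, and let $\omega$ be a smooth closed $4$-form representing its real first Pontryagin class. If $\omega$ is generic, then there is a smooth Riemannian metric $g_1$ on $M$ with
\[
p_1(g_1)=\omega .
\]
The metric $g_1$ may be chosen arbitrarily $C^0$-close to any given metric $g_0$. In particular, the Pontryagin forms of metrics contain an open and dense subset of the class.
\end{thm}

\begin{proof}
Write $\omega=p_1(g_0)+d\alpha$ and define $\Phi$ by \eqref{eq:Phi}. Put $s_0=1000$ and $\delta_0=\eps^{240s_0}$. For small $\eps$, Lemma \ref{lem:first} with $n$ large gives a triple $w_0$ satisfying the hypotheses of Lemma \ref{lem:second} for $(s_0,\delta_0)$, with $\|w_0-w_*\|_2=O(\eps^{1/3})$.

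Fix such an $\eps$, and put $\delta_{i+1}=\delta_i^{5/4}$. Define $s_{i+1}=s_i+1$ if
\[
\delta_{i+1}\leq\min\big(\delta(s_i+1),\,\eps^{240(s_i+1)}\big),
\]
and $s_{i+1}=s_i$ otherwise. Then $s_i\to\infty$. Lemma \ref{lem:second} produces successive triples $w_i$ satisfying its hypotheses for $(s_i,\delta_i)$. Here the condition $\|w_i-w_*\|_2\leq\eta/2$ persists because $\sum\delta_i^{1/4}$ is small. For every $r$ we eventually have $\|w_{i+1}-w_i\|_r\leq\delta_i^{1/4}$. So the $w_i$ converge to a smooth $w=(h,X,b)$ with $\Phi(w)=0$.

Thus $g=G+\eps h$ has $p_1(g)=f_X^*\omega$, and $g_1=\eps^2(f_X^{-1})^*g$ has $p_1(g_1)=\omega$. Since $h$ is bounded and $\|X\|_1=O(\eps^{1/3})$, the metric $g_1$ tends uniformly to $g_0$ as $\eps\to0$.
\end{proof}

The proof gives somewhat more, because it prescribes the Chern-Simons form modulo exact forms. Recall from \cite{ChS} that a metric $g$ determines a differential character $\hat p_1(g)$, with curvature $p_1(g)$ and characteristic class $p_1(M)\in H^4(M;\mathbb Z)$.

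\begin{cor}\label{cor:char}
On a closed six-manifold, every differential character with characteristic class $p_1(M)$ and generic curvature equals $\hat p_1(g_1)$ for some smooth metric $g_1$.
\end{cor}

\begin{proof}
Write $[\beta]$ for the character given by integrating a $3$-form $\beta$. The given character has the form $\chi=\hat p_1(g_0)+[\alpha]$, and we run the proof above with this $\alpha$. The variation and homotopy formulas give $\hat p_1(g)=\hat p_1(g_0)+[CS(G,g)]$ and $f_X^*\chi=\chi+[H(X)]$. So $\Phi(w)=0$ implies $\hat p_1(g)=f_X^*\chi$, that is, $\hat p_1(g_1)=\chi$.
\end{proof}

\begin{rmk}
Genericity of $\omega$ enters only through \eqref{eq:generic}, in Lemma \ref{lem:second}. It could be dropped if the conclusion of Proposition \ref{prop:areas} held for all $C$ outside a semialgebraic set of codimension seven. We have not been able to prove this.
\end{rmk}

\appendix
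\section{Calculation of two good pairs}

We give the examples used in Lemma \ref{lem:Z} and Proposition \ref{prop:areas}. Both rely on the following observation. Suppose the $s_a$ are distinct and
\begin{equation}\label{eq:pattern}
W_{ak}=0,\qquad W_{4k}=-W_{5k}\neq0\qquad\text{for all }a,k\leq3 .
\end{equation}
After dividing their $k$-th entries by $W_{4k}$, the vectors \eqref{eq:good} are non-zero multiples of $(1)_k$, $(1/(s_k-s_4))_k$ and $(1/(s_k-s_5))_k$. These are independent, because a relation among them would give a non-zero polynomial of degree at most two with roots $s_1,s_2,s_3$.

\begin{ex}[$\psi$ is decomposable]\label{ex:dec}
Choose generic $p,p'\in V$, and let $T_a=e_a\wedge\theta_a$ with
\[
(\theta_1,\dots,\theta_5)=(p,\ p',\ p+p',\ 0,\ 0).
\]
Then $\sigma_T(A)=\sum_{a\leq3}A_a\wedge e_a\wedge\theta_a$ is annihilated by the decomposable form $\psi=\star(p\wedge p')$. Expanding in the basis $e_1,e_2,e_3,p,p'$ shows that the three spaces $V\wedge e_a\wedge\theta_a$, $a\leq3$, are independent. Each has dimension three.

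Given any $v_1,v_2,v_3\in V$, we can choose $c_a$ so that the $v_a+c_a\theta_a$ are the first three rows of a symmetric matrix. Indeed, this is a system of three linear equations whose determinant is, up to sign,
\[
p_2\,p'_3\,(p_1+p'_1)-p'_1\,p_3\,(p_2+p'_2)\neq0 .
\]
So $\sigma_T$ has rank nine. Its kernel is spanned by the diagonal matrices and $A=e_4\odot e_5$. For generic $p,p'$ we have $\psi(e_4,e_5,e_k)\neq0$ for $k\leq3$. Thus \eqref{eq:pattern} holds for any diagonal $S$ with distinct entries, and $(S,T)$ is good.
\end{ex}

\begin{ex}[$\psi$ is not decomposable]\label{ex:nondec}
Let $y\neq0$ and $v=e_1+e_2$, and put
\[
T_1=e_{45},\quad T_2=ye_{23},\quad T_3=0,\quad T_4=e_{15}+e_4\wedge(v+e_3),\quad T_5=e_5\wedge v .
\]
Then $\sum e_a\wedge T_a=0$. Split $V=\R^3\oplus\R^2$. For block diagonal $A$,
\[
\sigma_T(A)=(A_{11}-A_{44})e_{145}+(A_{13}-A_{45})e_{345}+A_{12}(e_{245}+ye_{123}).
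\]
For $A=x\odot e_4+x'\odot e_5$ with $x,x'\in\R^3$,
\[
\sigma_T(A)=e_4\wedge\big(yx_2e_{23}-x\wedge(v+e_3)\big)+e_5\wedge\big(yx'_2e_{23}-x'\wedge v+x\wedge e_1\big).
\]
The second map is injective. If the first bracket vanishes, wedging it with $v+e_3$ gives $x_2=0$. Then $x$ is parallel to $v+e_3$, and so $x=0$. The same argument now gives $x'=0$.

Hence $\sigma_T$ has rank nine, and
\[
\psi=e_{123}-ye_{245}=e_2\wedge(e_{31}-ye_{45})
\]
is not decomposable. The kernel does not depend on $y$. It consists of the block diagonal matrices with $A_{12}=0$, $A_{11}=A_{44}$ and $A_{13}=A_{45}$.

Choose generic $S$ and $A$ in the kernel. Then $S$ has distinct eigenvalues, and the $2\times2$ blocks of $S$ and $A$ do not commute. Also $e_2$ is a cyclic vector for the $3\times3$ block of $S$, since $S_{12}=0$ and $S_{23}S_{13}\neq0$. So $e_2$ has a non-zero component along each eigenvector of that block. Number these three eigenvectors first. Then \eqref{eq:pattern} holds with $e_{245}$ in place of $\psi$. The determinant of \eqref{eq:good} for $\psi$ is therefore a polynomial in $y$ in which $y^3$ has non-zero coefficient, and $(S,T)$ is good for large $y$.
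\end{ex}

\end{document}
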